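\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\DN}{\mathsf{DN}}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\dist}{dist}
\newcommand{\I}{\mathscr I}
\newcommand{\Ncal}{\mathcal N}
\newcommand{\Pcal}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\msf}{\mathsf m}
\newcommand{\nsf}{\mathsf n}

\begin{document}

\title[Compactness of Steklov isospectral surfaces]
{Compactness of Steklov isospectral surfaces and the determinant of the Dirichlet-to-Neumann operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper determines the topological types of oriented surfaces for which all Steklov isospectral families of metrics are precompact. They are the surfaces of genus zero and the torus with one boundary component. The only possible degeneration is a loss of genus, and for the one-holed torus this is prevented by the determinant of the Dirichlet-to-Neumann operator. For every other type of positive genus, and for arbitrary boundary lengths, it does occur. In particular, the Steklov spectrum does not determine the genus. The construction also gives an infinite dimensional isospectral deformation of a convex planar domain.
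\end{abstract}
\maketitle

\section{Statement of results}

By a \emph{surface} we mean a compact oriented Riemannian surface $M$ with nonempty smooth boundary, connected unless stated otherwise. The \emph{Dirichlet-to-Neumann operator} $\DN(M)$ sends a function on $\partial M$ to the outward normal derivative of its harmonic extension. Its eigenvalues $0=\sigma_0<\sigma_1\le\cdots$ form the \emph{Steklov spectrum}. They determine the number $n$ and the lengths $b_1,\dots,b_n$ of the boundary components \cite{GPPS}.

The spectrum depends only on the conformal structure of $M$ and the length element of $\partial M$. We call two surfaces \emph{equivalent} if these data are isomorphic. A family is \emph{precompact} if every sequence in it has a subsequence which is, up to equivalence, a sequence of metrics on a fixed manifold converging in $C^\infty$ to a metric. Each equivalence class contains a unique flat metric. For flat metrics, and for hyperbolic metrics with geodesic boundary, our notion is the usual $C^\infty$ precompactness modulo diffeomorphisms.

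When is an isospectral family precompact? The method of Osgood, Phillips and Sarnak \cite{OPS} suggests studying the normalized determinant
$$
\I(M):=\frac{\Det^\ast\DN(M)}{\ell(\partial M)}\ ,
$$
which is a conformal invariant \cite{GG} and equals $1$ for a disk \cite{EW}. From a gluing formula for $\I(M)$, Wentworth \cite[Thm.\ 1.2, Cor.\ 1.3]{W} deduced that $-\log\I$ is proper on the moduli space of hyperbolic surfaces of genus $g$ with geodesic boundary of fixed lengths exactly when $g=0$. It follows that isospectral families of such surfaces are precompact in genus zero.

For general metrics, precompactness was proved for disks by Jollivet and Sharafutdinov \cite{JS}, after Edward \cite{E}, and for annuli by Jin and Wang \cite{JW1}. The strongest results known to us are those of \cite{JW2}. They cover planar domains, and genus zero surfaces whose hyperbolic uniformizations are assumed to have bounded boundary length. None of this decides the question in positive genus, since the failure of one spectral invariant to be proper says nothing about the others. Our main result gives the answer for all metrics and all topological types.

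\begin{theorem}\label{thm:main}
Fix integers $g\ge0$, $n\ge1$ and positive numbers $b_1,\dots,b_n$. Every Steklov isospectral family of surfaces of genus $g$ with boundary lengths $b_1,\dots,b_n$ is precompact if and only if $g=0$ or $(g,n)=(1,1)$.
\end{theorem}

\noindent
Each implication comes from a more precise statement. The first describes limits of isospectral surfaces in any genus.

\begin{theorem}\label{thm:limit}
Let $M_j$ be a sequence of Steklov isospectral surfaces of genus $g$. There is a surface $M_\infty$ of genus at most $g$, with the same spectrum, such that the following holds along a subsequence. With the boundaries identified by arc length, the integral kernel of $\DN(M_j)-\DN(M_\infty)$ tends to zero in $C^\infty$. If $M_\infty$ has genus $g$, then $M_j\to M_\infty$ in $C^\infty$, up to equivalence.
\end{theorem}

\noindent
Thus the surfaces of least genus with a given spectrum always form a compact set. The second statement shows that the genus can drop.

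\begin{theorem}\label{thm:genus}
Fix $b_1,\dots,b_n>0$, and set $g_0=1$ if $n=1$ and $g_0=0$ if $n\ge2$. There is a single sequence which, for every $g\ge g_0$, is the Steklov spectrum of a surface of genus $g$ with these boundary lengths. For every $g>g_0$, the surfaces of genus $g$ with this spectrum do not form a precompact family.
\end{theorem}

\noindent
Surfaces of different genus were known to have nearby Dirichlet-to-Neumann operators (see \cite{K}), but we know of no earlier example with equal spectra. The value of $g_0$ is optimal, because $\I(M)=1$ characterizes the disk when $n=1$ (Lemma \ref{lem:det}). This also accounts for the case $(1,1)$ of Theorem \ref{thm:main}. We do not claim that our examples are hyperbolic with geodesic boundary. For that smaller class, precompactness in the remaining types is not settled here.

To prove Theorem \ref{thm:genus} we construct a simply connected surface near which $\I(M)=1$ is the \emph{only} relation among the eigenvalues, in a suitable weighted norm (Proposition \ref{prop:chart}). The effect of a thin handle on the whole spectrum can then be cancelled by changing the boundary. There are infinitely many parameters to spare, and this has a consequence of separate interest.

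\begin{theorem}\label{thm:deform}
In every $C^\infty$ neighborhood of the unit disk there is a continuous family, parametrized by a ball in $\ell^\infty$, of strictly convex planar domains with real analytic boundary which are pairwise noncongruent and all have the same Steklov spectrum.
\end{theorem}

\noindent
Isospectral \emph{pairs} of such domains were recently found by Hu, Shi and Tang \cite{HST} by Sunada's method, which is not used here.

\section{Gluing formulas}

\subsection{Preliminary remarks on traces and determinants}
Identify the oriented boundary of $M$ with $\Gamma=\bigsqcup_i\mathbb R/b_i\mathbb Z$ by arc length $s$, and write
$$
\Lambda=\DN(M)\ ,\quad D=-i\,d/ds\ ,\quad N=|D|\ ,\quad R=\Lambda-N\ .
$$
Let $\mu_0\le\mu_1\le\cdots$ be the eigenvalues of $N$. It is known that $R$ has a smooth kernel and that $\sigma_j-\mu_j=O(j^{-\infty})$ (see \cite{GPPS}). We have
\begin{equation}\label{eqn:trace}
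\tr R=\sum_{j\ge0}(\sigma_j-\mu_j)\ .
\end{equation}
Indeed, for almost every $t\in[0,1]$ the derivative of the sum of the first $m$ eigenvalues of $N+tR$ is the trace of $R$ on the span of corresponding eigenvectors. Integrate in $t$ and let $m\to\infty$, by dominated convergence. If $n=1$, then $\Det^\ast N=b_1$, and the same argument for the logarithms of the positive eigenvalues gives
\begin{equation}\label{eqn:product}
\I(M)=\prod_{j\ge1}\frac{\sigma_j}{\mu_j}=\det(N^{-1/2}\Lambda N^{-1/2})\ .
\end{equation}
The last expression is a Fredholm determinant on functions of mean zero.

If $u$ is the harmonic extension of a complex valued function $f$, Stokes' theorem gives
\begin{equation}\label{eqn:positive}
\langle(\Lambda-D)f,f\rangle=4\int_M|u_{\bar z}|^2dx\,dy\ ,\qquad
\langle(\Lambda+D)f,f\rangle=4\int_M|u_{z}|^2dx\,dy\ .
\end{equation}
In particular, $\Lambda\ge\pm D$.

The disk case of the next lemma is due to Edward and Wu \cite{EW}. In positive genus, Korikov and Kokotov \cite{KK} compute $\I(M)$ from the square of the Hilbert transform $D^{-1}\Lambda$. We include a short proof of what we need along the same lines.

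\begin{lemma}\label{lem:det}
If $n=1$, then $\I(M)\ge1$, with equality if and only if $g=0$.
\end{lemma}

\begin{proof}
On functions of mean zero, set $K=N^{-1/2}\Lambda N^{-1/2}$ and $J=K^{-1/2}(DN^{-1})K^{-1/2}$. By \eqref{eqn:positive}, $J$ is a self-adjoint contraction. Since $(DN^{-1})^2=1$, we have $\det J^2=(\det K)^{-2}$. Hence $\I(M)\ge1$, with equality if and only if $J^2=1$. By \eqref{eqn:positive}, this means that every harmonic function of finite energy is the sum of a holomorphic and an antiholomorphic function. That is true on a disk.

Conversely, if it is true on $M$, then $\ast du$ is exact for every smooth harmonic $u$. Let $\eta$ be a closed and coclosed $1$-form whose pullback to $\partial M$ vanishes. Then $\int_{\partial M}u\,{\ast\eta}=\int_M\eta\wedge\ast du=0$ for all such $u$. So $\eta$ vanishes along $\partial M$, and hence everywhere by unique continuation. These forms represent $H^1(M,\partial M;\mathbb R)$, so $g=0$.
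\end{proof}

\subsection{Capping off the boundary}
Let $U$ be the disjoint union of $n$ open unit disks. Identify $\partial U$ with $\Gamma$ at constant speed, reversing orientation, and give it the length element $ds$. Then $\DN(\overline U)=N$. By conformal welding, $X=M\cup_\Gamma\overline U$ is a closed Riemann surface in which $M$ and $\overline U$ are smoothly and conformally embedded.

Mark three points in each disk, and let $U^\ast$ be their complement in $U$. Fix a smooth probability measure $\msf$ with compact support in $U^\ast$. Let $G$ be the Green function of $X$ normalized by
$$
-\Delta G(\cdot,w)=\delta_w-\msf\ ,\qquad \int G(\cdot,w)\,d\msf=0\ .
$$
Put $d(z,w)=|z-w|$ if $z,w\in\overline U$ lie in the same disk, and $d(z,w)=1$ otherwise. Define
\begin{equation}\label{eqn:Q}
Q(z,w)=G(z,w)+\frac1{2\pi}\log d(z,w)\ ,\qquad S=(\Lambda+N)^{-1}-(2N)^{-1}\ ,
\end{equation}
where each inverse is taken to be zero on the null space. The operator $S$ is smoothing.

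\begin{lemma}\label{lem:cap}
The function $Q$ is smooth on $\overline U\times\overline U$. It is the image of the kernel of $S$ under a continuous affine map $C^\infty(\Gamma\times\Gamma)\to C^\infty(\overline U\times\overline U)$ that is independent of $M$. Conversely, $Q$ determines $\Lambda$.
\end{lemma}

\begin{proof}
Let $G_U$ and $\Pcal$ be the Dirichlet Green operator and the Poisson operator of $U$. Let $\nsf$ be a smooth signed measure of total mass zero with compact support in $U$, and solve $-\Delta u=\nsf$ on $X$. On $U$ we have $u=G_U\nsf+\Pcal\varphi$, where $\varphi=u|_\Gamma$. Matching normal derivatives along $\Gamma$ gives $(\Lambda+N)\varphi=\Pcal^\ast\nsf$. Thus, up to a constant,
$$
u|_U=\bigl(G_U+\Pcal(\Lambda+N)^{-1}\Pcal^\ast\bigr)\nsf\ .
$$
On each disk $\Pcal(2N)^{-1}\Pcal^\ast$ has kernel $-\frac1{2\pi}\log|1-z\bar w|$. The operator in parentheses therefore has kernel $G_1=-\frac1{2\pi}\log d+\Pcal S\Pcal^\ast$, and
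$$
G(z,w)=\iint G_1\,d(\delta_z-\msf)\,d(\delta_w-\msf)\ .
$$
This proves the first two assertions. The third follows because the functions $\Pcal^\ast\nsf$ are dense among functions of mean zero.
\end{proof}

\subsection{Attaching tubes}
In this subsection surfaces may be disconnected, but each component has boundary. Let $B$ be a finite union of disjoint closed disks in the interior of a surface $\Omega$. Form $\Omega'$ by replacing $B$ with a surface $Y$ having the same boundary, and set $W=\DN(Y)-\DN(B)$.

Let $P:L^2(\partial\Omega)\to L^2(\partial B)$ be harmonic extension to $\Omega$ followed by restriction. Let $\Ncal$ be the Neumann jump operator of $\Omega$ across $\partial B$, with Dirichlet conditions on $\partial\Omega$, as in \cite{BFK,W}. The kernel of $\Ncal^{-1}$ is the restriction of the Dirichlet Green function of $\Omega$. We shall use the Krein type formula
\begin{equation}\label{eqn:krein}
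\DN(\Omega')=\DN(\Omega)+P^\ast VP\ ,\qquad V=W(1+\Ncal^{-1}W)^{-1}\ .
\end{equation}
To verify it, let $h$ be the restriction to $\partial B$ of the harmonic extension of $f$ to $\Omega'$. Matching normal derivatives gives $\Ncal(h-Pf)+Wh=0$. The operator $\Ncal+W$ is invertible, being the jump operator of $\Omega'$. Finally, Green's formula on $\Omega\setminus B$ gives $\DN(\Omega')f-\DN(\Omega)f=P^\ast Wh$.

Now suppose $B$ is a union of euclidean disks, and let $p_e,q_e$ be finitely many distinct interior points. To attach a \emph{tube of weight} $\lambda_e>0$, remove the disks of radius $\exp(-\pi/\lambda_e)$ about $p_e$ and $q_e$, and glue by $(w-p_e)(w'-q_e)=\exp(-2\pi/\lambda_e)$. If $\lambda_e=0$ we do nothing. Call the result $Y$.

\begin{lemma}\label{lem:tube}
The operator $W$ is norm continuous in $(p_e,q_e,\lambda_e)$, including where some weights vanish. If $u$ is harmonic on $B$ with boundary value $f$, then locally uniformly in the points,
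$$
\langle Wf,f\rangle=\sum_e\lambda_e|u(p_e)-u(q_e)|^2+O\bigl(\max_e\lambda_e^2\bigr)\|f\|^2\ .
$$
\end{lemma}

\begin{proof}
Choose disjoint disks of fixed radius $\rho_e$ about $p_e$ and $q_e$. The tube replaces these two disks by a cylinder of circumference $2\pi$ and length $L=2\pi/\lambda_e+2\log\rho_e$. On the nonconstant Fourier modes, the Dirichlet-to-Neumann operators of the cylinder and of the two disks differ by $O(e^{-L})$. On the constant modes, the energy of the cylinder is $2\pi/L=\lambda_e+O(\lambda_e^2)$ times the squared difference of the two mean values. The difference of the operators is norm continuous in $\lambda_e\ge0$. Now apply \eqref{eqn:krein} with $B$ in the role of $\Omega$, and use the mean value property of $u$.
\end{proof}

\section{Limits of isospectral surfaces}

\subsection{Two a priori estimates}
Let $e_0,e_1,\dots$ be an orthonormal basis of eigenfunctions of $D$ with $Ne_j=\mu_je_j$, and let $R_{lm}$ be the matrix of $R$. By \eqref{eqn:positive}, $R_{jj}\ge0$. Positivity of this kind is used in \cite{JS,JW2} to estimate zeta values. Here it bounds the entire kernel, independently of the genus.

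\begin{lemma}\label{lem:kernel}
Set $\epsilon_m=\sum_{j\ge m}(\sigma_j-\mu_j)$. Then $|R_{lm}|^2\le\epsilon_m(2\mu_l+\epsilon_0)$ for $l\le m$. Consequently, the kernels of the operators $R$ of an isospectral family are bounded in $C^\infty(\Gamma\times\Gamma)$.
\end{lemma}

\begin{proof}
The variational principle for sums of eigenvalues gives $\sum_{j<m}\sigma_j\le\sum_{j<m}(\mu_j+R_{jj})$. Together with \eqref{eqn:trace}, this yields
$$
0\le R_{mm}\le\sum_{j\ge m}R_{jj}\le\epsilon_m\ .
$$
Also $R_{ll}\le\tr R=\epsilon_0$, which settles the case $l=m$. For $l<m$, choose $A=\Lambda\pm D$ with the sign for which $A_{mm}=R_{mm}$. Then $A\ge0$, $A_{lm}=R_{lm}$, and $A_{ll}\le2\mu_l+\epsilon_0$. Apply the Cauchy-Schwarz inequality to $A$. The last assertion holds because $\epsilon_m=O(m^{-\infty})$ and $\epsilon_m$ depends only on the spectrum.
\end{proof}

\begin{lemma}\label{lem:regular}
Let $X$ be a closed connected Riemann surface, $f:U\to X$ an injective holomorphic map, and $G$ the Green function normalized by $f_\ast\msf$. Suppose that
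$$
Q(z,w)=G(f(z),f(w))+\frac1{2\pi}\log d(z,w)
$$
extends smoothly to $\overline U\times\overline U$. Then $f$ extends to a smooth embedding of $\overline U$. The $C^\infty$ bounds on $f$ are uniform when the complex structure of $X$, the measure $f_\ast\msf$, and $Q$ range over compact sets in the $C^\infty$ topology.
\end{lemma}

\begin{proof}
For a fixed metric on $X$, the function $G+\frac1{2\pi}\log\dist$ is bounded. Hence $\dist(f(z),f(w))$ is comparable to $d(z,w)$, and $f$ extends to a bi-Lipschitz embedding of $\overline U$. Near the image of any point of $\overline U$, take a holomorphic coordinate. In it, $2\pi G(\zeta,\zeta')=-\log|\zeta-\zeta'|+h(\zeta,\zeta')$ with $h$ smooth. Letting $w\to z$ gives
$$
\log|f'(z)|=h(f(z),f(z))-2\pi Q(z,z)\ .
$$
Applying $\partial_z$, we obtain $f''=h_1(f)(f')^2+h_2(z)f'$ with $h_1,h_2$ smooth. Since $|f'|$ is bounded above and below, induction bounds all derivatives of $f$, and $f$ is an immersion up to the boundary. For the uniformity, note that holomorphic coordinates, and with them $h$, may be chosen to vary continuously in $C^\infty$ with the complex structure and the measure.
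\end{proof}

\subsection{Proof of Theorem \ref{thm:limit}}
We first take the limit of the operators, and then realize it by a surface.

\medskip\noindent{\bf Step 1}.
By Lemma \ref{lem:kernel} we may assume that $R_j\to R_\infty$ in $C^\infty(\Gamma\times\Gamma)$. The operator $\Lambda_\infty=N+R_\infty$ has the same spectrum as the $\DN(M_j)$, so its null space consists of the constants. Hence $(\DN(M_j)+N)^{-1}\to(\Lambda_\infty+N)^{-1}$ in norm. Applying the resolvent identity twice shows that the kernels of the operators $S_j$ in \eqref{eqn:Q} converge in $C^\infty$.

Let $f_j:\overline U\to X_j$ be the inclusions into the capped surfaces. By Lemma \ref{lem:cap}, $Q_j\to Q_\infty$ in $C^\infty(\overline U\times\overline U)$, where $Q_\infty$ is obtained from $\Lambda_\infty$ by the same formula.

\medskip\noindent{\bf Step 2}.
Let $X_j^\ast$ be the complement of the $3n$ marked points, with its complete hyperbolic metric. We use Deligne-Mumford compactness in the following form (see \cite[Ch.\ IV]{H}). After passing to a subsequence, there are a stable marked curve of arithmetic genus $g$ and embeddings into $X_j$ of open sets exhausting the complement of its nodes. Under these embeddings the complex structures converge in $C^\infty_{loc}$, and so do the hyperbolic metrics away from the marked points. For each $\epsilon>0$, the $\epsilon$-thick part of $X_j^\ast$ eventually lies in the image of a fixed compact set free of nodes and marked points.

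The maps $f_j:U^\ast\to X_j^\ast$ do not increase hyperbolic distances. In each component of $U^\ast$, fix a figure eight around two of the marked points. Its image carries a noncyclic subgroup of $\pi_1(X_j^\ast)$. It therefore meets a fixed thick part, and cannot shrink to a point. It follows that the images of any compact subset of $U^\ast$ stay in the $\epsilon$-thick part for some $\epsilon>0$.

Thus a subsequence of $f_j$ converges in $C^\infty_{loc}(U^\ast)$ to a holomorphic map $f$ into the normalization of the stable curve, and $f$ is nonconstant on each disk. By Hurwitz's theorem $f$ is injective. In particular it has finite area, so it extends to an injective holomorphic map on $U$. Let $X$ be the union of those components of the normalization that meet $f(U)$.

\medskip\noindent{\bf Step 3}.
Let $\nsf$ be a smooth signed measure of total mass zero with compact support in $U^\ast$, and set $u_j=\int G_j(\cdot,f_j(w))\,d\nsf(w)$. By Step 1, the $u_j$ are uniformly bounded on $f_j(\overline U)$. By the maximum principle, they are uniformly bounded on $X_j$. A subsequence converges away from the nodes to a bounded solution of $-\Delta u=f_\ast\nsf$, and the singularities at the nodes are removable.

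So $f_\ast\nsf$ has mass zero on every component of $X$. Since $\nsf$ is arbitrary, $X$ is connected. Moreover $\int u\,df_\ast\msf=0$, so $u=\int G(\cdot,f(w))\,d\nsf(w)$, where $G$ is the Green function of $X$ normalized by $f_\ast\msf$. Letting $\nsf$ approach $\delta_w-\msf$, we find
$$
G(f(z),f(w))+\frac1{2\pi}\log d(z,w)=Q_\infty(z,w)\ .
$$
By Lemma \ref{lem:regular}, $M_\infty=X\setminus f(U)$ is a smooth connected surface of genus at most $g$. Give its boundary the length element $f_\ast ds$. Then $\DN(M_\infty)=\Lambda_\infty$ by Lemma \ref{lem:cap}.

\medskip\noindent{\bf Step 4}.
Suppose $X$ has genus $g$. Then the dual graph of the stable curve is a tree, and all other components are spheres. These have no marked points, since $X$ contains all of them. A leaf other than $X$ would be unstable, so there are no nodes.

We may therefore regard the $X_j$ as a convergent sequence of complex structures on $X$. By the uniformity in Lemma \ref{lem:regular}, $f_j\to f$ in $C^\infty(\overline U)$. Hence there are diffeomorphisms $\psi_j\to\mathrm{id}$ of $X$ with $\psi_j\circ f=f_j$. Their restrictions $M_\infty\to M_j$ preserve the boundary length element, and pull the conformal structures back to a sequence converging to that of $M_\infty$. \qed

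\section{Simply connected surfaces}

\subsection{Eigenvalues and Grunsky coefficients}
For a complex sequence $\beta=(\beta_k)_{k\ge1}$, set $\|\beta\|=\sup k^3|\beta_k|$ and $\phi(z)=z+\sum_{k\ge1}\beta_kz^{-k}$. The classical Grunsky coefficients $c_{km}=c_{mk}$ and Faber polynomials $F_k$ (see \cite[Ch.\ 3]{P}) are defined by
$$
\log\frac{\phi(z)-\phi(\zeta)}{z-\zeta}=-\sum_{k,m\ge1}c_{km}z^{-k}\zeta^{-m}\ ,\qquad
\log\frac{\phi(\zeta)-w}{\zeta}=-\sum_{k\ge1}\frac{F_k(w)}k\zeta^{-k}\ .
$$
Putting $w=\phi(z)$ gives
\begin{equation}\label{eqn:faber}
F_k(\phi(z))=z^k+k\sum_{m\ge1}c_{km}z^{-m}\ .
\end{equation}

The difference quotient of $\phi$ equals $1-\sum_{k,m\ge1}\beta_{k+m-1}z^{-k}\zeta^{-m}$. Double series with coefficients $O((k+m)^{-3})$ form a Banach algebra, because $\sum(k+m)^{-3}<\infty$. So do single series with coefficients $O(k^{-3})$. We may therefore expand both logarithms. There is a small absolute constant $\rho_0$ such that, for $\|\beta\|\le\rho_0$ and $w$ in $B_0=\{|w|\le\rho_0\}$, the map $\phi$ is injective on $|z|\ge1$ and
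\begin{gather}
|c_{km}|\le C(k+m)^{-3}\ ,\qquad |F_k(w)|\le Ck^{-2}\ ,\qquad c_{k1}=\beta_k\ ,\label{eqn:bounds}\\
c_{kk}=\beta_{2k-1}+\frac12\sum_{l+l'=2k-2}\min(l,l')\beta_l\beta_{l'}+O(\|\beta\|^3k^{-3})\ .\label{eqn:ckk}
\end{gather}

For small $r>0$, let $\Omega_\beta\supset B_0$ be the domain bounded by the curve $\theta\mapsto\phi(e^{i\theta}/r)$. We give its boundary the length element $d\theta$, rather than the euclidean one. Introduce the weights
$$
a_k=\frac{r^k}{k^2}\ ,\qquad \gamma_k=\frac{r^{2k}}k\ ,\qquad \kappa_1=1\ ,\quad \kappa_k=\frac{k+1}{k-1}\quad(k\ge2)\ .
$$
Note that $a_k^2/\gamma_k=k^{-3}$.

\begin{lemma}\label{lem:blocks}
For small $r$, the positive Steklov eigenvalues of $\Omega_\beta$ are
\begin{equation}\label{eqn:sd}
\sigma_k^\pm=k+2\kappa_kr^2a_k^2\,s_k\pm2\gamma_k\,d_k\ ,\qquad k\ge1\ ,
\end{equation}
where $d_k\ge0$ and, uniformly in $k$ and $\beta$,
\begin{equation}\label{eqn:leading}
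s_k=k^6\beta_k\bar\beta_k+O(r^2)\ ,\qquad d_k^2=k^6c_{kk}\bar c_{kk}+O(r^4)\ .
\end{equation}
If $\bar\beta$ is treated as an independent variable, with $\bar c_{km}=c_{km}(\bar\beta)$, then $s_k$ and $d_k^2$ extend holomorphically and \eqref{eqn:leading} still holds. Finally, the harmonic extension of a normalized eigenfunction for $\sigma_k^\pm$ is bounded on $B_0$ by $C_ra_k$, where $C_r$ depends only on $r$.
\end{lemma}

\begin{proof}
Now write $e_k=e^{ik\theta}$. Define $Te_0=0$ and, for $k\ge1$,
$$
Te_k=k\sum_{m\ge1}r^{k+m}c_{km}e_{-m}\ ,\qquad Te_{-k}=k\sum_{m\ge1}r^{k+m}\bar c_{km}e_m\ .
$$
Let $\pi_k$ be the projection to the span $\mathcal E_k$ of $e_k$ and $e_{-k}$. By \eqref{eqn:bounds},
$$
\|T\|,\ \|NT\|=O(r^2)\ ,\qquad \|T\pi_k\|,\ \|NT\pi_k\|,\ \|\pi_kNT\|=O(ra_k)\ .
$$
By \eqref{eqn:faber}, $(1+T)e_k$ is the boundary value of the holomorphic function $r^kF_k$, on which $\Lambda=D$. Taking conjugates as well, we obtain $\Lambda(1+T)=N(1-T)$. Thus
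$$
R=-2NT(1+T)^{-1}\ ,\qquad \|R\|=O(r^2)\ ,\qquad \|R\pi_k\|,\ \|\pi_kR\|=O(ra_k)\ .
$$
We use this formula to define $R$ when $\bar\beta$ is independent of $\beta$. None of the estimates below uses self-adjointness.

Let $S_k=(k-N)^{-1}(1-\pi_k)$, so that $\|S_k\|\le1$. The graph of $\Xi:\mathcal E_k\to\mathcal E_k^\perp$ is invariant under $N+R$ if
$$
\Xi=S_k\bigl(R(1+\Xi)-\Xi\pi_kR(1+\Xi)\bigr)\ .
$$
The right hand side preserves the unit ball and has Lipschitz constant $O(r^2)$ there. So there is a solution, holomorphic in $R$, with $\|\Xi\|=O(ra_k)$ and $\Xi=S_kR\pi_k+O(r^3a_k)$. On its graph, $N+R$ is conjugate to $k+H_k$, where
\begin{align*}
H_k&=\pi_kR(1+\Xi)\\
&=-2\pi_kNT\pi_k+\pi_k(2NT^2+4NTS_kNT)\pi_k+O(r^4a_k^2)\ .
\end{align*}
Since $T$ reverses the sign of the frequency, the second term is the scalar
$$
k^2\sum_{m\ge1}\Bigl(2m+\frac{4m^2}{k-m}\Bigr)r^{2k+2m}c_{km}\bar c_{km}\ ,
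$$
where the fraction is omitted for $m=k$. The terms with $m\ge2$ contribute $O(r^4a_k^2)$. Therefore
$$
H_k=-2k^2r^{2k}\begin{pmatrix}0&\bar c_{kk}\\ c_{kk}&0\end{pmatrix}+2\kappa_kk^2r^{2k+2}\beta_k\bar\beta_k+O(r^4a_k^2)\ .
$$
Set $s_k=\tr H_k/(4\kappa_kr^2a_k^2)$ and $d_k^2=((\tr H_k)^2-4\det H_k)/(16\gamma_k^2)$. This gives \eqref{eqn:leading}. In the self-adjoint case, since $\|R\|$ is small, $\Lambda$ has exactly two eigenvalues near each positive integer and no other positive eigenvalues. This proves \eqref{eqn:sd}.

A normalized eigenfunction has the form $v+\Xi v=(1+T)v+(\Xi-T)v$, with $v\in\mathcal E_k$ and $\|v\|\le1$. The first summand extends to a combination of $r^kF_k$ and its conjugate, which is $O(a_k)$ on $B_0$. The second has norm $O(a_k)$. For fixed $r$ the boundary curves form a $C^\infty$ compact family, so harmonic extension $L^2\to C^0(B_0)$ is uniformly bounded.
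\end{proof}

\subsection{Prescribing the eigenvalues}
To leading order, the $s_k$ record only the moduli of the $\beta_k$. The quadratic term in \eqref{eqn:ckk} will let us control the $d_k$ by the phases. Let $A$ be large, and set
$$
\hat\beta_2=Ae^{-i\pi/4}\ ,\qquad
\hat\beta_k=k^{-3}e^{-i\pi/4}\quad(k=1,4,6,8,\dots)\ ,\qquad
\hat\beta_k=k^{-3}\quad(k=3,5,7,\dots)\ .
$$
For small $\eta>0$, write $\beta_k=\eta\hat\beta_ke^{x_k+i\vartheta_k}$, where $x$ and $\vartheta$ are small real sequences in $\ell^\infty$. Define
$$
\Phi_r(x,\vartheta)=(y,t)\ ,\qquad y=\bigl((s_k)_{k\ge2},(d_k)_{k\ge1}\bigr)\ ,\quad t=(\vartheta_3,\vartheta_5,\dots)\ .
$$
These sequences carry the supremum norm. We have left out $s_1$, because by \eqref{eqn:product} and Lemma \ref{lem:det} it is determined by $y$.

\begin{proposition}\label{prop:chart}
There are $A,\eta,\delta>0$ and $y^0=(s^0,d^0)$ with $\inf_kd_k^0\ge2\delta$ such that the following holds for all small $r$. On the set $\|y-y^0\|\le\delta$, $\|t\|\le\delta$, the map $\Phi_r$ has a right inverse with values in $\|x\|,\|\vartheta\|\le\pi/8$. The resulting map $(y,t)\mapsto\beta(y,t)$ is continuous both in norm and for coordinatewise convergence.
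\end{proposition}

\begin{proof}
Define $\Phi_0$ by $s_k=k^6|\beta_k|^2$ and $d_k=k^3|c_{kk}|$, and put $(y^0,0)=\Phi_0(0)$. By \eqref{eqn:ckk}, $c_{kk}/\beta_{2k-1}=1+O_A(\eta)$ uniformly in $k$. So if $\eta$ is small, the $d_k^0$ are bounded above and away from zero.

We claim that the derivative of $\Phi_0$ at $0$ is invertible. The coordinates $d_1$ and $s_k$, $k\ge2$, depend only on $x$, and their derivative is diagonal with bounded inverse. The coordinate $t$ gives $\vartheta_3,\vartheta_5,\dots$. It remains to consider the derivative of $(\log d_k)_{k\ge2}$ in the variables $\vartheta_1,\vartheta_2,\vartheta_4,\vartheta_6,\dots$. By \eqref{eqn:ckk} and Cauchy's estimate, it is $\eta\mathcal L+O_A(\eta^2)$, where
$$
(\mathcal L\vartheta)_k=(2k-1)^3\sum_{l+l'=2k-2}\min(l,l')\real(i\hat\beta_l\hat\beta_{l'})\,\vartheta_l
$$
and $\vartheta_3=\vartheta_5=\dots=0$. Explicitly,
\begin{align*}
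(\mathcal L\vartheta)_2&=27\vartheta_1\ ,\qquad (\mathcal L\vartheta)_3=250A^2\vartheta_2+O(|\vartheta_1|)\ ,\\
(\mathcal L\vartheta)_k&=2A\Bigl(\frac{2k-1}{2k-4}\Bigr)^3(\vartheta_{2k-4}+\vartheta_2)+O(\|\vartheta\|)\ ,\qquad k\ge4\ .
\end{align*}
The implied constants are independent of $A$ and $k$, because the omitted terms do not involve $\hat\beta_2$ and $\sum l^{-2}<\infty$. The first two rows determine $\vartheta_1$ and $\vartheta_2$. For large $A$, the remaining system is uniformly diagonally dominant. Thus $\mathcal L$ is invertible on $\ell^\infty$. Fixing first $A$ and then $\eta$ proves the claim.

Now let $x,\vartheta$ be complex, and interpret $\bar\beta_k$ as $\eta\overline{\hat\beta_k}e^{x_k-i\vartheta_k}$. On a small ball, the numbers $k^6c_{kk}\bar c_{kk}$ lie in a fixed compact subset of the right half plane. By Lemma \ref{lem:blocks}, for small $r$ the map $\Phi_r$ is bounded on this ball and has holomorphic coordinates. It is therefore holomorphic, and $\Phi_r\to\Phi_0$ uniformly. By Cauchy's estimate, the convergence is $C^1$ on a smaller ball. The inverse function theorem now gives a closed real ball, independent of $r$, on which $\Phi_r$ is injective with Lipschitz inverse and whose image contains a fixed ball about $(y^0,0)$.

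This closed ball is compact for coordinatewise convergence. Such convergence implies $C^\infty$ convergence of the boundary curves, and hence convergence of each eigenvalue. So in this topology $\Phi_r$ is a continuous injection of a compact set, and its inverse is continuous.
\end{proof}

\subsection{Proof of Theorem \ref{thm:deform}}
Consider $\beta=\beta(y^0,t)$ with $\|t\|\le\delta$ and $\vartheta_3=0$. By \eqref{eqn:sd}, the eigenvalues $\sigma_k^\pm$ for $k\ge2$ and the difference $\sigma_1^+-\sigma_1^-$ are independent of $t$. Since $\I(\Omega_\beta)=1$, so is $\sigma_1^+\sigma_1^-$. The family is therefore isospectral.

An equivalence $\Omega_\beta\to\Omega_{\beta'}$ acts on the boundary by $\theta\mapsto\pm\theta+\theta_0$. Using the two maps $\phi$, extend it to a homeomorphism of the sphere that is conformal or anticonformal off an analytic curve, and hence everywhere. By the normalization at infinity, it is $w\mapsto e^{i\theta_0}w$ or $w\mapsto e^{i\theta_0}\bar w$. Accordingly, $\beta_k'=e^{i(k+1)\theta_0}\beta_k$ or $\beta'_k=e^{i(k+1)\theta_0}\bar\beta_k$. Since $\beta_3,\beta_3'>0$, we have $e^{4i\theta_0}=1$. The arguments of $\beta_1,\beta_2,\beta_1',\beta_2'$ all lie within $\pi/8$ of $-\pi/4$, and this leaves only the identity. So the surfaces are pairwise inequivalent.

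We pass to planar domains as in \cite{HST}. As $r\to0$, the curve $r\phi(e^{i\theta}/r)$ tends to $e^{i\theta}$ in $C^\infty$, uniformly in $\beta$. The normalized Riemann map thus identifies $\Omega_\beta$ with the unit disk carrying an analytic length element $\varrho\,d\theta$, where $\varrho\to1$ in $C^\infty$. Let $\psi$ be the holomorphic function with $\psi'$ nowhere zero, $|\psi'|=\varrho$ on the circle, $\psi(0)=0$ and $\psi'(0)>0$. It depends continuously on $t$ and is $C^\infty$ close to the identity. Hence it maps the disk bijectively onto a strictly convex analytic domain, which with its euclidean metric is equivalent to $\Omega_\beta$. \qed

\section{Changing the genus}

\subsection{Separation of the eigenvalues}
Set $\alpha_i=2\pi/b_i$. In this section $y=(y_1,\dots,y_n)$, where each $y_i$ has coordinates $s_{ik},d_{ik}$ and satisfies $\|y_i-y^0\|\le\delta$. Let $\Omega(y)$ be the disjoint union of the surfaces $\Omega_{\beta(y_i,0)}$, with length elements $d\theta/\alpha_i$. Its boundary lengths are $b_1,\dots,b_n$. Its positive eigenvalues are $\sigma_\nu=\alpha_i\sigma_k^\pm(y_i)$, indexed by $\nu=(i,k,\pm)$. Since we make no arithmetic assumption on the $b_i$, we must first keep the eigenvalues of different components apart.

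\begin{lemma}\label{lem:separate}
There are $r,c,\delta'>0$ and $y^\ast$ such that, for $\|y-y^\ast\|\le\delta'$, each $\sigma_\nu$ is simple and has distance at least $c\gamma_k$ from the rest of the spectrum of $\Omega(y)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:blocks}, $\sigma_\nu=\alpha_i(k\pm2\gamma_kd_{ik})+O(r^2\gamma_k)$, and $\gamma_k\le r^2$. Join the pairs $(i,k)$ and $(j,m)$ when $|\alpha_ik-\alpha_jm|\le r$. If $nr<\min\alpha_i$, each connected cluster contains at most one pair for each $i$. For small $r$, eigenvalues from different clusters are at least $r/2$ from each other and from zero.

Put $c=\delta\min\alpha_i/(10n)$. Run through each cluster in order of nonincreasing $k$, hence of nondecreasing $\gamma_k$. At each stage choose $d_{ik}^\ast$ within $\delta/2$ of $d_k^0$ so that the two numbers $\alpha_i(k\pm2\gamma_kd_{ik}^\ast)$ have distance at least $2c\gamma_k$ from those already chosen. This is possible because it excludes at most $4n$ intervals of length $2c/\alpha_i$. The two numbers are also at least $2c\gamma_k$ apart, since $d_{ik}^\ast\ge\delta$. Set $s_{ik}^\ast=s_k^0$. As $c$ is independent of $r$, the errors $O((r^2+\delta')\gamma_k)$ are absorbed when $r$ and $\delta'<\delta/2$ are small.
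\end{proof}

From now on $r$ is fixed, and constants may depend on it. Let $B=B_1\sqcup\dots\sqcup B_n$ consist of the copies of $B_0$ in $\Omega(y)$. Let $u_\nu$ be a real normalized eigenfunction for $\sigma_\nu$, extended harmonically, and put $v_\nu=u_\nu|_{\partial B}$. By Lemma \ref{lem:blocks}, $|u_\nu|\le Ca_k$ on $B$. Replace $B$ by a surface $Y$ as in \eqref{eqn:krein}, and call the result $M$.

\begin{lemma}\label{lem:perturb}
For small $\|W\|$, uniformly in $\|y-y^\ast\|\le\delta'$, the spectrum of $M$ consists of one eigenvalue
\begin{equation}\label{eqn:shift}
\tilde\sigma_\nu=\sigma_\nu+\langle Wv_\nu,v_\nu\rangle+O(\|W\|^2a_k^2)
\end{equation}
for each $\nu$, and of $n$ small eigenvalues. The latter agree up to $O(\|W\|^2)$ with the eigenvalues of the compression of $P^\ast WP$ to the locally constant functions.
\end{lemma}

\begin{proof}
Let $\Lambda_0=\DN(\Omega(y))$. In \eqref{eqn:krein}, $P$ and $\Ncal^{-1}$ are uniformly bounded, so $V=W+O(\|W\|^2)$. Suppose $(\Lambda_0+P^\ast VP)f=\sigma f$ with $f\ne0$. Let $\sigma_\ast$ be an eigenvalue of $\Lambda_0$ nearest to $\sigma$, and let $\Pi$ be its eigenprojection. Every other eigenvalue $\sigma'$ satisfies $|\sigma'-\sigma|\ge|\sigma'-\sigma_\ast|/2$. By Lemma \ref{lem:separate}, the operator $Z=P(1-\Pi)(\Lambda_0-\sigma)^{-1}P^\ast$ satisfies
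$$
\|Z\|\le C+C\sum_k\frac{a_k^2}{\gamma_k}\le C'\ .
$$
The eigenvalue equation gives $(1+ZV)Pf=P\Pi f$. For small $\|W\|$ it follows that $\Pi f\ne0$, and that
$$
(\sigma-\sigma_\ast)\Pi f=\Pi P^\ast V(1+ZV)^{-1}P\Pi f\ .
$$
If $\sigma_\ast=\sigma_\nu$, this is \eqref{eqn:shift}. If $\sigma_\ast=0$, it gives $\sigma=O(\|W\|)$.

The same argument applies to $tV$ for $0\le t\le1$. It confines the spectrum to intervals of radius $C\|W\|a_k^2$ about the $\sigma_\nu$ and of radius $C\|W\|$ about zero. These intervals are disjoint, so the number of eigenvalues in each is independent of $t$. The last assertion is first order perturbation theory for the eigenvalue zero, which is uniformly isolated.
\end{proof}

\subsection{Proof of Theorem \ref{thm:genus}}
We attach tubes to $\Omega(y)$ and then restore a prescribed spectrum by a fixed point argument.

\medskip\noindent{\bf Step 1}.
Let $\eps>0$ be small. If $n\ge2$, attach for $e=1,\dots,n-1$ a tube of weight $\eps\omega_e$ from $p_e\in B_e$ to $q_e\in B_{e+1}$. If $n=1$, attach one tube of weight $\eps\omega_1$ between two points $p_1,q_1\in B_1$. The result is connected and has genus $g_0$. The points and the numbers $\omega_e>0$ will range over a fixed compact set, chosen in Step 2. We also allow further tubes, provided that they change $W$ by at most $\eps^2$ in norm. All estimates below are independent of these further tubes.

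Define $\tilde y$ from the numbers $\tilde\sigma_\nu/\alpha_i$ by \eqref{eqn:sd}. By \eqref{eqn:shift},
\begin{equation}\label{eqn:y}
\|\tilde y-y\|\le C\eps\ .
\end{equation}
For each $i$, set
$$
\tau_i=\sum_{k,\pm}\log\frac{\tilde\sigma_{(i,k,\pm)}}{\alpha_ik}=\sum_{k,\pm}\log\frac{\tilde\sigma_{(i,k,\pm)}}{\sigma_{(i,k,\pm)}}\ .
$$
The second equality is the identity $\I=1$ for the $i$-th component of $\Omega(y)$. Divide the small eigenvalues by $\eps$, and let $\tilde E_1,\dots,\tilde E_{n-1}$ be the elementary symmetric functions of the resulting numbers. Put
$$
\tilde\zeta=(\tilde E_1,\dots,\tilde E_{n-1},\tau_1/\eps,\dots,\tau_n/\eps)\in\mathbb R^{2n-1}\ .
$$

For fixed $\eps$, \emph{the pair $(\tilde y,\tilde\zeta)$ determines the spectrum of $M$}. Indeed, $\tilde y$ gives the $\tilde\sigma_\nu$ with $k\ge2$, and the difference of each pair with $k=1$. Then $\tau_i$ gives the product of that pair. One small eigenvalue is zero, and the $\tilde E_l$ give the others.

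\medskip\noindent{\bf Step 2}.
We compute the limit of $\tilde\zeta$ as $\eps\to0$ with $\|y-y^\ast\|\le\sqrt\eps$. By Lemmas \ref{lem:tube} and \ref{lem:perturb},
\begin{equation}\label{eqn:tau}
\frac{\tau_i}\eps\longrightarrow\sum_e\omega_e\sum_{\nu=(i,k,\pm)}\frac{(u_\nu(p_e)-u_\nu(q_e))^2}{\sigma_\nu}\ ,
\end{equation}
where the right hand side is evaluated at $y^\ast$. The convergence is uniform, because the terms are $O(a_k^2)$ and each is continuous in $y$, the eigenvalues being simple. Likewise $\tilde E_l\to E_l(\omega)$. Here $E_l(\omega)$ is the $l$-th elementary symmetric function of the eigenvalues of the weighted graph Laplacian with quadratic form $\sum_e\omega_e(f_e-f_{e+1})^2$, relative to $\sum_ib_if_i^2$.

We claim that one can select $2n-1$ real parameters $\xi$ for which the limit $\Theta(\xi)$ of $\tilde\zeta$ is a local diffeomorphism at some point.

If $n=1$, fix $p_1\ne q_1$ and take $\xi=\omega_1$. The coefficient of $\omega_1$ in \eqref{eqn:tau} is positive. Otherwise, by completeness of the eigenfunctions, all harmonic functions would agree at $p_1$ and $q_1$.

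If $n\ge2$, the linear forms $f_e-f_{e+1}$ are independent. By the Cauchy-Binet formula, $E_l$ is a combination with positive coefficients of all squarefree monomials of degree $l$ in $\omega$. Its lexicographic leading monomial is $\omega_1\cdots\omega_l$. So $E_1,\dots,E_{n-1}$ are algebraically independent, and their Jacobian is nonzero at some positive $\omega$.

Next, $u_\nu$ is supported on one component of $\Omega(y)$. The limit in \eqref{eqn:tau} is therefore
$$
\omega_iK_i(p_i)+\omega_{i-1}K_i(q_{i-1})\ ,\qquad K_i=\sum_{\nu=(i,k,\pm)}u_\nu^2/\sigma_\nu\ ,
$$
where the terms with $\omega_0$ and $\omega_n$ are omitted. The function $K_i$ is smooth in the interior of $B_i$, and $\Delta K_i=2\sum|\nabla u_\nu|^2/\sigma_\nu$ is positive off a discrete set. Hence its gradient is nonzero on a dense open set. Choose all the points in these sets, and distinct. Let each of $p_1,\dots,p_{n-1},q_{n-1}$ move on a short segment in the direction of the gradient, and keep the other points fixed. Let $\xi$ consist of $\omega$ and these $n$ displacements. The derivative of $\Theta$ is block triangular with invertible diagonal blocks, which proves the claim.

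We may thus use $\zeta=\Theta(\xi)$ as the parameter, ranging over a small closed ball $\mathcal Z$ with center $\zeta^\ast$.

\medskip\noindent{\bf Step 3}.
The set $\mathcal K=\{\|y-y^\ast\|\le\sqrt\eps\}\times\mathcal Z$ is convex, and it is compact for coordinatewise convergence. By \eqref{eqn:y} and Step 2, we can fix $\eps$ so small that
$$
\Psi(y,\zeta)=(y^\ast+y-\tilde y,\ \zeta^\ast+\zeta-\tilde\zeta)
$$
maps $\mathcal K$ to itself, whichever further tubes allowed in Step 1 are present.

Given $g\ge g_0$, attach $g-g_0$ further tubes of a common weight $\lambda>0$. Place their ends at fixed distinct points of $B_1$, away from the first tubes. By Lemma \ref{lem:tube}, for every sufficiently small $\lambda$ they change $W$ by at most $\eps^2$, uniformly on $\mathcal Z$. The surface $M$ now has genus $g$.

The map $\Psi$ is continuous for coordinatewise convergence. Indeed, by Proposition \ref{prop:chart} the boundary curves vary continuously in $C^\infty$. By \eqref{eqn:krein} and Lemma \ref{lem:tube}, each eigenvalue of $M$ is then continuous, and the series for $\tau_i$ converge uniformly.

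By the Schauder-Tychonoff theorem, $\Psi$ has a fixed point. There $(\tilde y,\tilde\zeta)=(y^\ast,\zeta^\ast)$. By Step 1, the spectrum of the corresponding surface $M_{g,\lambda}$ is independent of both $g$ and $\lambda$.

Finally, suppose $g>g_0$. Then $M_{g,\lambda}$ contains a nonseparating annulus whose modulus tends to infinity as $\lambda\to0$. Along a convergent sequence of metrics, the moduli of essential annuli are bounded. So the family $\{M_{g,\lambda}\}$ is not precompact. \qed

\subsection{Proof of Theorem \ref{thm:main}}
Apply Theorem \ref{thm:limit} to an isospectral sequence. If $g=0$, the genus cannot drop. If $(g,n)=(1,1)$, then $\I(M_\infty)=\I(M_j)>1$, so $M_\infty$ has genus one by Lemma \ref{lem:det}. In both cases a subsequence converges. In every other case $g>g_0$, and Theorem \ref{thm:genus} gives an isospectral family that is not precompact. \qed

\end{document}
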